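\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath, amsfonts, amssymb, amsthm}
\def\E{\mathbb E}
\def\Prob{\mathbb P}
\def\cH{\mathcal H}
\def\cT{\mathcal T}
\def\cD{\mathcal D}
\def\cN{\mathcal N}
\def\cR{\mathcal R}
\def\1{\mathbf 1}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}
\title{Bounded gaps between primes whose shifts factor in a prescribed way}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix $m\geq1$, real numbers $0\leq\sigma_1<\sigma_2\leq1$ and a sign $\varsigma$. We show that for all but finitely many integers $d$ there are infinitely many tuples of primes $p_1<\cdots<p_{m+1}$, with $p_{m+1}-p_1$ bounded independently of $d$, such that
$$
p_i^{\sigma_1}<P^+(p_i+d)<p_i^{\sigma_2}\qquad\text{and}\qquad(-1)^{\Omega(p_i+d)}=\varsigma
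$$
for every $i$. Here $P^+$ is the largest prime factor.
\end{abstract}
\maketitle

\section{Introduction}

Zhang's theorem on prime gaps \cite{Z} was extended by Maynard \cite{M} and Tao to clusters of any size: there are infinitely many tuples of primes $p_1<\cdots<p_{m+1}$ with $p_{m+1}-p_1\ll m^3e^{4m}$. With the twin prime problem in mind, one asks what can be said at the same time about the factorizations of the shifted primes $p_i+d$. Li and Pan \cite{LP} proved that one may require
\begin{equation}\label{lp}
p_{m+1}-p_1\ll m^4e^{8m},\qquad \Omega(p_i+2)\ll m\quad(1\leq i\leq m+1),
\end{equation}
and B.~Chen \cite{C} improved the constants. These results come from sieving out the small prime factors of $p_i+2$. They do not decide the parity of $\Omega(p_i+2)$, and they do not make the largest prime factor very large or very small.

Until recently such questions were open even for one prime. For example, $P^+(p-1)\leq p^{\sigma}$ was known to hold infinitely often only down to $\sigma=0.2844$ \cite{L}. The preprints \cite{O1,O2} now give the Poisson--Dirichlet law for $p-1$ and infinitely many primes with $\mu(p-1)=1$. Hughes \cite{H}, following L\"u, Wang and Wu, treats general multiplicative functions at $p+d$. However, these works do not supply a Bombieri--Vinogradov theorem for the primes they produce, so the Maynard--Tao sieve cannot be applied to them.

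We obtain bounded gaps between such primes by another route. Let $\lambda$ be the Liouville function and $\rho$ the Dickman function, with $\rho(\infty)=0$.

\begin{theorem}\label{main}
Let $m\geq1$, $0\leq\sigma_1<\sigma_2\leq1$ and $\varsigma\in\{1,-1\}$, and put $\varrho=\frac12\big(\rho(1/\sigma_2)-\rho(1/\sigma_1)\big)$. For all but finitely many integers $d$, there are infinitely many tuples of primes $p_1<\cdots<p_{m+1}$ with
$$
p_{m+1}-p_1=O(e^{20m/\varrho})
$$
such that, for $1\leq i\leq m+1$,
\begin{equation}\label{special}
p_i^{\sigma_1}<P^+(p_i+d)<p_i^{\sigma_2},\qquad \lambda(p_i+d)=\varsigma.
\end{equation}
The implied constant is absolute.
\end{theorem}

Thus, given $m$ and $\epsilon>0$, for all but finitely many $d$ there are bounded clusters of $m+1$ primes of each of the following kinds:
\begin{itemize}
\item near twins, meaning that $p+d=aq$ with $q$ prime and $a\leq p^{\epsilon}$;
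\item primes for which $p+d$ has no prime factor above $p^{\epsilon}$;
\item primes for which $\Omega(p+d)$ has a prescribed parity.
\end{itemize}
For small $\epsilon$, none of these seems to have been known for any shift, even with $m=1$. The theorem has two limitations. The proof bounds the number of exceptional shifts but does not locate them, so we cannot assert the conclusion for $d=2$. Also, $\Omega(p_i+d)$ is not bounded, so we do not obtain bounded gaps between Chen primes.

The proof is a second moment argument in $d$. Its main input, Theorem \ref{corr}, removes a sieve majorant for a prime $k$-tuple from a two-point correlation. Averaging over a shift is also the basis of work of Lichtman and Ter\"av\"ainen \cite{LT}, who use a power of $\log x$ many shifts. We can use only boundedly many. As in \cite{T,HR,O1}, we exploit the invariance of a function under multiplication by small primes. The mechanism here is a bounded number of applications of Cauchy's inequality, which gather these primes into pairs of integers having abnormally many prime factors. The divisors needed at each step are found by the method of Maier and Tenenbaum \cite{MT}. We do not use the results of \cite{H,O1,O2}.

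In what follows $p$ is a prime, $P^-(n)$ and $P^+(n)$ are the least and greatest prime factors of $n$, and $P(z)=\prod_{p\leq z}p$. The functions $\omega$, $\Omega$, $\tau$ have their usual meanings. If $G$ is a periodic function on the integers, $\E G$ is its mean over a period. With respect to $\E$, the residues modulo distinct primes are independent.

\section{A sieve majorant against a two-point correlation}

Fix an admissible set $\cH$ of $k$ integers, that is, one which omits a residue class modulo every prime. Put $F(n)=\prod_{h\in\cH}(n+h)$. Let $x$ be large and define
$$
z_0=x,\qquad z_{\ell+1}=\exp\big(\sqrt{\log z_\ell}\big).
$$
For $\ell\geq1$ let $\nu_\ell$ be the indicator function of $(F(n),P(z_\ell))=1$, divided by its mean. This mean is $\asymp(\log z_\ell)^{-k}$.

Let $0<\theta\leq1/(10k)$. Let $\lambda_q^+$ be the upper bound weights of the fundamental lemma \cite[Lemma 6.3]{IK}, of dimension $k$ and level $x^\theta$, for the primes $z_1<p\leq x^{\theta^2}$. In particular $\lambda_1^+=1$ and $|\lambda_q^+|\leq1$. Put
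$$
\psi(n)=\frac1{V^+}\sum_{q\mid F(n)}\lambda_q^+\geq0,\qquad \nu_0=\nu_1\psi,
$$
where $V^+\asymp(\log x)^{-k/2}$ is chosen so that $\E\psi=1$. Then
\begin{equation}\label{major}
\nu_0(n)\gg_{\cH,\theta}(\log x)^k\qquad\text{whenever }P^-(F(n))>x^{\theta^2}.
\end{equation}

\begin{theorem}\label{corr}
There are $\theta_0,c>0$, depending only on $k$, with the following property. Let $0<\theta\leq\theta_0$, and let $d,d'$ be distinct integers outside $\cH$. Let $f:\mathbb N\to[-1,1]$ satisfy
\begin{equation}\label{stable}
f(an)=\xi(a)f(n)\qquad\text{whenever }P^+(a)\leq z_1,
\end{equation}
where $\xi:\mathbb N\to\{1,-1\}$ is completely multiplicative. If $z_\ell$ is sufficiently large in terms of $\cH,\theta,d,d'$, then
$$
\sum_{x<n\leq2x}\big(\nu_0(n)-\nu_\ell(n)\big)f(n+d)f(n+d')\ll_{\cH,\theta,d,d'}\frac{x}{(\log\log z_\ell)^{c}}.
$$
\end{theorem}

It is essential that $\theta_0$ does not depend on $d$ and $d'$. The rest of this section is the proof. Implied constants may depend on $\cH,\theta,d,d'$. The letter $C$ denotes a constant of the same kind, which may change from line to line. We begin with a version of the Kubilius model.

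\begin{lemma}\label{model}
Let $|G(t)|\leq1$, and suppose that $G(t)$ depends only on which primes $p\leq z_1$ divide which of $s$ given integral linear forms in $t$. Let $n_1(t),\ldots,n_v(t)$ be integral linear forms with leading coefficients in $[1,z_1]$, where $0\leq v\leq1/(4\theta)$. Put $G_1(t)=G(t)\prod_{i\leq v}\psi(n_i(t))$. Then for every interval $I$,
$$
\sum_{t\in I}G_1(t)=|I|\,\E G_1+O_s\big(|I|e^{-\sqrt{\log x}/20}+x^{3/4}\big).
$$
\end{lemma}

\begin{proof}
For $p\leq z_1$ let $\Sigma_p$ be the set of roots modulo $p$ of those among the $s$ forms that are not constant modulo $p$. Let $g$ be the product of the primes $2s<p\leq z_1$ with $t\in\Sigma_p$. Then $G$ is constant on each cell obtained by fixing $g$ and $t\bmod gP(2s)$.

Put $D=x^{1/10}$, and restrict $t\in I$ to a class modulo $q$, where $(q,P(z_1))=1$. By the fundamental lemma, a cell of density $\pi$ with $g\leq D$ contains
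$$
\pi\frac{|I|}{q}\Big(1+O\big(e^{-\log D/\log z_1}\big)\Big)+O\big(D(\log D)^s\big)
$$
such $t$. There are $O(D(\log D)^s)$ of these cells. By Rankin's trick, the other cells have total density at most
$$
D^{-1/\log z_1}\prod_{p\leq z_1}\Big(1+\frac{s(p^{1/\log z_1}-1)}{p}\Big)\ll e^{-\log D/\log z_1},
$$
and we bound the number of $t$ in them by subtraction. So the sum of $G$ over our class is
$$
\frac{|I|}{q}\Big(\E G+O\big(e^{-\sqrt{\log x}/10}\big)\Big)+O(x^{1/4}).
$$
Expanding $\prod\psi(n_i(t))$ gives at most $C^{\omega(q)}$ classes to each squarefree modulus $q\leq x^{1/4}$ coprime to $P(z_1)$, with coefficients $O((\log x)^C)$. Summing over them proves the lemma.
\end{proof}

We shall compare consecutive weights. Fix $\ell\geq0$, suppose that $L=\log z_\ell$ is large, and put
$$
y=\exp(L^{1/10000}),\qquad H=\exp(L^{9/20}),\qquad z'=z_{\ell+1}=\exp(L^{1/2}).
$$
Each of $L,y,H,z'$ exceeds any fixed power of the one before. Since $\log\log z_\ell=2\log\log z_{\ell+1}$, Theorem \ref{corr} will follow by summing the estimate
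\begin{equation}\label{onestep}
\sum_{x<n\leq2x}\big(\nu_\ell(n)-\nu_{\ell+1}(n)\big)f(n+d)f(n+d')\ll x(\log L)^{-c}.
\end{equation}

We have $\nu_\ell-\nu_{\ell+1}=\nu_{\ell+1}\Psi$, where $\Psi(n)$ depends only on the set of primes in $(z',z_\ell]$ that divide $F(n)$. For $\ell\geq1$ we have $\Psi\ll L^{k/2}$. For $\ell=0$ we have $\Psi=\psi-1\ll L^{k/2}2^{v}$, where $v$ is the size of that set. Hence in both cases, for every fixed $s\geq1$,
\begin{equation}\label{psi}
\E\Psi=0,\qquad \E\Psi^2\ll L^{3k},\qquad \E|\Psi|^s+\frac1x\sum_{x<n\leq2x}|\Psi(n)|^s\ll_sL^{C_s}.
\end{equation}

Put $c_0=10^{-5}$. Fix an integer $j\geq2$, depending only on $k$, such that $2^j\geq10k$ and $K=2^{j-1}c_0$ satisfies
\begin{equation}\label{jchoice}
K\log(K/e)\geq(10k+45)2^j.
\end{equation}
We take $\theta_0=2^{-j-3}$. For $0\leq i\leq j$ let
$$
e_i=(k+11)2^i-9,\qquad U_i=L^{(5k+22)2^i},\qquad X_i=xU_0\cdots U_{i-1}.
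$$

Our first task is to find divisors of $n+d$ and $n+d'$ whose sizes are related in a prescribed way. For a finite set $R$ of primes write $\|R\|=\sum_{p\in R}\log p$. A \emph{$\pi$-sample} of a set keeps each element independently with probability $\pi$.

\begin{lemma}\label{collision}
Let $(\kappa,\pi)$ be $(2,\,0.726)$ or $(1.452,\,0.5)$. Let $L^{1/5}\leq S\leq L^{2/5}$ and $1/\log L\leq\delta\leq1/2$. Let $\Pi$ be a random set containing each prime $p\not\equiv1\pmod{1009}$ in $(y,e^S]$ independently with probability $\kappa/(p-k)$. Let $R$ be a $\pi$-sample of $\Pi$, and put
$$
\Gamma(\Pi)=\sum_{v\in\mathbb Z}\Prob\big(\lfloor\|R\|\rfloor=v\mid\Pi\big)^2.
$$
Then $\Prob\big(\Gamma(\Pi)>\delta^{-C_0}/S\big)\ll\delta$ for an absolute constant $C_0\geq1$.
\end{lemma}

\begin{proof}
Put $g=\pi^2+(1-\pi)^2$ and $\phi(v)=g+(1-g)\cos v\in[0,1]$. If $R'$ is an independent sample, the characteristic function of $\|R\|-\|R'\|$ given $\Pi$ is $\prod_{p\in\Pi}\phi(t\log p)$. The Fej\'er kernel therefore gives
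\begin{equation}\label{fejer}
\Gamma(\Pi)\ll\int_0^1\prod_{p\in\Pi}\phi(t\log p)\,dt.
\end{equation}
Let $\kappa'=1007\kappa/1008$. In the two cases $\kappa'\log(1/g)$ equals $1.013\ldots$ and $1.005\ldots$ respectively.

Let $s_1=\lfloor\log(S/\log y)\rfloor$, so that $s_1\geq0.9995\log S-1$. For an integer $s\leq s_1$ let $\Pi(s)$ be the set of $p\in\Pi$ with $\log p>Se^{-s}$. Its expected size is $\kappa's+O(1)$. By Chernoff's inequality there is an integer $s_0=O(\log(1/\delta))$, with an absolute implied constant, such that the event
$$
\mathcal E:\qquad|\Pi(s)|\geq0.999\kappa's\quad\text{for all }s_0\leq s\leq s_1
$$
has probability $1-O(\delta)$.

For $e^{s_0}/S\leq t\leq1$ take $s=\min(\lfloor\log(tS)\rfloor,s_1)$. On $\mathcal E$, the integrand of \eqref{fejer} is at most $g^{0.999\kappa's}\prod_{p\in\Pi(s)}\big(\phi(t\log p)/g\big)$. The expectation of the last product is at most
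$$
\exp\bigg(\kappa\Big(\frac1g-1\Big)\sum_{\substack{Se^{-s}<\log p\leq S\\ p\not\equiv1\ (1009)}}\frac{\cos(t\log p)}{p-k}\bigg)\ll1.
$$
Here we used the prime number theorem in progressions, together with $t\leq1$ and $tSe^{-s}\geq1$. So the integrand, restricted to $\mathcal E$, has expectation $O((tS)^{-1.003})$. It follows that $\1_{\mathcal E}\Gamma(\Pi)$ has expectation $O(e^{s_0}/S)$, and Markov's inequality completes the proof.
\end{proof}

Let $\cR$ be the set of primes $p\equiv1\pmod{1009}$ in $(y,\exp(L^{1/10})]$. Call $n$ \emph{good} if there are squarefree integers $r$ and $\alpha_i,\beta_i,\gamma_i$ $(0\leq i<j)$, all at most $H$ and free of primes $p\leq y$, with the following properties.
\begin{itemize}
\item[(G1)] $\gamma_0=1$. For $1\leq i<j$, the product $r\alpha_0\cdots\alpha_{j-1}\beta_i$ is a squarefree divisor of $n+d$, and $\gamma_i\mid\beta_0\mid n+d'$.
\item[(G2)] $r$ is a product of at least $c_0\log L$ primes of $\cR$. No prime of $\cR$ divides $\beta_0$, and $\tau(\beta_0)\leq L$.
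\item[(G3)] The following ratios lie in $[1/3,3]$:
$$
\frac{\beta_0}{U_0\alpha_0},\qquad \frac{r\beta_i}{U_i\alpha_i\gamma_i}\prod_{i'<i}U_{i'}\alpha_{i'}\quad(1\leq i<j).
$$
\end{itemize}
Goodness depends only on the two sets of primes in $(y,H]$ that divide $n+d$ and $n+d'$. For each good $n$ we fix one choice of these integers, depending only on the two sets. We call them the \emph{data} of $n$ and write $r(n)$, $\alpha_i(n)$ and so on.

\begin{lemma}\label{good}
Among the integers with $(F(n),P(z'))=1$, those that are not good have relative density $O((\log L)^{-c})$, where $c>0$ depends only on $k$.
\end{lemma}

\begin{proof}
In this probability space the primes $p\in(y,H]$ behave independently. Each divides $n+d$ with probability $1/(p-k)$, divides $n+d'$ with the same probability, and never divides both. Put $c=1/(2(C_0+1)j)$ and $\delta=(\log L)^{-c}$.

Let $r$ be the product of the primes of $\cR$ dividing $n+d$. By Chebyshev's inequality, with probability $1-O(1/\log L)$ we have $c_0\log L\leq\omega(r)\leq\log L$, and $n+d'$ has at most $\log L$ prime factors in $(y,H]$. The last property will give $\tau(\beta_0)\leq L$.

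Consider the scales $S=2^{(j+6)v}L^{1/5}\leq L^{2/5}$, where $v=0,1,\ldots$. There are $\gg\log L$ of them. For one scale put $Y=S/\delta$. Let $\Pi_1$ and $\Pi_2$ be the sets of primes $p\not\equiv1\pmod{1009}$ in $(y,e^S]$ dividing $n+d$ and $n+d'$, and let $\Pi=\Pi_1\cup\Pi_2$. Call $R\subseteq\Pi$ \emph{rich} if $\lfloor\|R'\|\rfloor$ takes at least $\delta^{C_0}S$ values as $R'$ runs over the subsets of $R$. Call the scale \emph{favourable} if $\|\Pi\|\leq Y$ and $\lfloor\|R\|\rfloor$ takes at least $\delta^{C_0}S/4$ values on rich sets $R$.

Each scale is favourable with probability $1-O(\delta)$. Indeed, $\|\Pi\|$ has mean $O(S)$. Let $R$ be a $0.726$-sample of $\Pi$. By the second case of Lemma \ref{collision} and Cauchy's inequality, $R$ is rich with probability $1-O(\delta)$. Hence $\Prob(R\text{ is rich}\mid\Pi)\geq1/2$ with probability $1-O(\delta)$. When this holds, Cauchy's inequality shows that $\lfloor\|R\|\rfloor$ takes at least $1/(4\Gamma(\Pi))$ values on rich sets, and the first case of Lemma \ref{collision} applies. By Markov's inequality, at least half of the scales are favourable with probability $1-O(\delta)$.

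Now condition on $r$ and on the behaviour of all primes $p\not\equiv1\pmod{1009}$, and take a favourable scale. We seek a rich $R$, subsets $R_1,\ldots,R_{j-1}$ of $R$, and distinct primes $q_*,q_0,\ldots,q_{j-1}\equiv1\pmod{1009}$ such that (G3) holds for
\begin{gather*}
\alpha_0=q_0\prod_{p\in\Pi_1\setminus R}p,\qquad \beta_0=q_*\prod_{p\in\Pi_2\cap R}p,\\
\alpha_i=q_i,\qquad\beta_i=\prod_{p\in\Pi_1\cap R_i}p,\qquad\gamma_i=\prod_{p\in\Pi_2\cap(R\setminus R_i)}p\qquad(1\leq i<j).
\end{gather*}
It suffices that the following hold with an error of at most $1$:
\begin{align*}
\log q_0&=\|R\|-\|\Pi_1\|+\log(q_*/U_0),\\
\log q_i&=\|R_i\|-\|\Pi_2\cap R\|+\log(r/U_i)+\sum_{i'<i}\log(U_{i'}\alpha_{i'})\qquad(1\leq i<j).
\end{align*}
Choose $\log q_*\in[10Y,20Y]$. Since $\|\Pi\|\leq Y$, while $\log r$ and the $\log U_i$ are $o(Y)$, these equations put every $\log q_i$ in $J=[Y,2^{j+5}Y]$. In particular all the data are at most $H$.

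Given $q_*$, there are at least $\delta^{C_0}S/4$ disjoint unit intervals of permitted values of $\log q_0$, each with an associated rich set $R$. Given the earlier choices, there are at least $\delta^{C_0}S$ such intervals for $\log q_i$. So the sum of $1/(q_*q_0\cdots q_{j-1})$ over the permitted tuples is $\gg\delta^{(C_0+1)j}=(\log L)^{-1/2}$.

For a permitted tuple, consider the event that among the primes $p\equiv1\pmod{1009}$ with $\log p\in J$, exactly $q_*$ divides $n+d'$ and exactly $q_0,\ldots,q_{j-1}$ divide $n+d$. It has probability $\gg1/(q_*q_0\cdots q_{j-1})$, and at most $j!$ of these events occur together. So a favourable scale yields (G1) and (G3) with conditional probability $\gg(\log L)^{-1/2}$. The intervals $J$ of different scales are disjoint, so these trials are independent. The probability that $\gg\log L$ of them all fail is $O(\delta)$.
\end{proof}

By Lemmas \ref{model} and \ref{good}, the sum of $\nu_\ell(n)+\nu_{\ell+1}(n)$ over the $n\in(x,2x]$ that are not good is $O(x(\log L)^{-c})$. Fix a prime $W$ exceeding the diameter of $\cH$, and a class $n_0\bmod W$. A \emph{leaf} is a good $n\in(x,2x]$ with $n\equiv n_0\pmod W$ and $(F(n),P(z'))=1$. On leaves, $\nu_{\ell+1}$ is a constant of size $O(L^{k/2})$. Hence \eqref{onestep} is reduced to showing that
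\begin{equation}\label{goal}
\bigg|\sum_{n\text{ a leaf}}\Psi(n)f(n+d)f(n+d')\bigg|<xL^{-k-1}.
\end{equation}

We now describe the configurations produced by Cauchy's inequality. A \emph{tree} $T$ of level $i\leq j$ will be a tuple of $2^i$ leaves. It carries two marked leaves $n,n'$ and positive integers $w,w',A,B$. We always write $u=w-w'$. If $i<j$, we also write
$$
\alpha=\alpha_i(n),\quad\beta=\beta_i(n'),\quad\gamma=\gamma_i(n'),\qquad a=\alpha\gamma,\quad b=B\beta.
$$
A tree of level $0$ is a leaf $n$, with
$$
n'=n,\quad w=n+d,\quad w'=n+d',\quad A=r(n),\quad B=1.
$$
Two trees $T,\tilde T$ of level $i<j$ are \emph{compatible} if $a=\tilde a$ and $w'/b=\tilde w'/\tilde b$. Their concatenation $T_*$ is then a tree of level $i+1$. Its marked leaves are $n_*=n$ and $n'_*=\tilde n$, and
\begin{equation}\label{merge}
w_*=\frac{w\tilde b}{a},\qquad w_*'=\frac{\tilde wb}{a},\qquad A_*=\frac{A\tilde b}{\gamma},\qquad B_*=\frac{\tilde Ab}{\tilde\gamma}.
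\end{equation}
Compatibility gives
\begin{equation}\label{ustar}
au_*=u\tilde b-\tilde ub.
\end{equation}
By induction from (G1) and \eqref{merge}, a tree of level $i\geq1$ satisfies $\beta_0(n')\mid A$, $\beta_0(n)\mid B$ and
\begin{equation}\label{ww}
w=\frac{A(n+d)}{(r\alpha_0\cdots\alpha_{i-1})(n)},\qquad w'=\frac{B(n'+d)}{(r\alpha_0\cdots\alpha_{i-1})(n')}.
\end{equation}
Thus $A\mid w$, $B\mid w'$, $\gamma\mid A$, $a\mid w$ and $b\mid w'$, and the quotients in \eqref{merge} are integers. The numbers $A,B,a,b$ are at most $H^C$ and have all their prime factors in $(y,H]$. No $\gamma$ has a prime factor in $\cR$, so
\begin{equation}\label{reserve}
\text{the product of $r$ over the $2^i$ leaves of $T$ divides $AB$.}
\end{equation}

The \emph{shape} of a tree of level $0$ is $r(n)$. The \emph{extended shape} of a tree consists of its shape and $(\alpha,\beta,\gamma)$. The shape of $T_*$ is the pair of extended shapes of $T$ and $\tilde T$. There are at most $H^C$ shapes. A shape is determined by the data of the leaves, and it determines $A$, $B$ and $u$.

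Let $\Psi(T)$ be the product of $\Psi$ over the leaves of $T$. A family $\cT$ of trees of level $i$ is \emph{regular} if it has the following properties.
\begin{itemize}
\item[(R1)] Whether a tree belongs to $\cT$ depends only on the data of its leaves.
\item[(R2)] Every member has $w\asymp X_i$ and $0<|u|\ll X_i/x$, and also $b\asymp aU_i$ if $i<j$.
\item[(R3)] Every member has $AB$ squarefree.
\item[(R4)] Let $N(w,w')$ be the sum of $|\Psi(T)|$ over the members with given $w,w'$. Then $\sum_{w,w'}N(w,w')^s\ll_sxL^{C_s}$ for every fixed $s\geq1$.
\end{itemize}
By (R2) we have $0<|u|<y$, and therefore $(A,B)=(a,b)=1$. By (R3) and \eqref{reserve}, the leaves of a member are distinct. We put
$$
S(\cT)=\bigg|\sum_{T\in\cT}\Psi(T)f(w)f(w')\bigg|,\qquad M(\cT)=\max\bigg(1,\sum_{\mathfrak s}\frac1{AB}\bigg),
$$
where $\mathfrak s$ runs over the shapes that occur in $\cT$. The next lemma is where the oscillation of $\Psi$ is used.

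\begin{lemma}\label{orth}
Let $\cT$ be a regular family of level $i$, and let $\chi(T)$ be any function of the data of the leaves of $T$. Then
$$
\sum_{w,w',\chi}\bigg|\sum_{\substack{T\in\cT\\ \text{with these }w,w',\chi}}\Psi(T)\bigg|^2\ll L^{3k2^i}X_iM(\cT).
$$
\end{lemma}

\begin{proof}
Fix a shape. Solving \eqref{merge} backwards expresses each leaf as an increasing affine function of $w$, whose coefficients are rationals of height at most $H^C$. Conversely, suppose that the values of these functions at an integer $w$ are leaves whose data agree with the shape. Then \eqref{ustar} shows that they form a tree with this shape and this value of $w$.

Expand the square, and fix the shapes $\mathfrak s,\mathfrak s'$ of the two trees. These have the same $u$. Require that all $2^{i+1}$ affine functions be integral, and that $A\mid w$ and $B\mid w-u$ for $\mathfrak s$. If these conditions are consistent, they amount to $w=w_0+Qt$ with $AB\mid Q$ and $Q\leq H^C$. The leaves become integral linear forms $n_v(t)$ with leading coefficients $c_v\in[1,H^C]$. The contribution of $\mathfrak s,\mathfrak s'$ is
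\begin{equation}\label{pairsum}
\sum_{t\in I}G(t)\prod_{v\leq2^{i+1}}\Psi(n_v(t)),
\end{equation}
where $I$ is an interval of length $O(X_i/(AB))$. By (R1), $G(t)\in\{0,1\}$ depends only on which primes $p\leq z'$ divide the forms $n_v(t)+h$ with $h\in\cH\cup\{d,d',-n_0\}$. By Lemma \ref{model} and independence, \eqref{pairsum} equals
$$
|I|\cdot\E G\cdot\E\prod_v\Psi(n_v(t))+O\big(X_ie^{-\sqrt{\log x}/30}\big).
$$
For $\ell=0$ we used $2^{i+1}\leq1/(4\theta)$ here. For $\ell\geq1$ the factors $\Psi$ involve only primes $p\leq z_1$ and are $O(L^{k/2})$.

We may assume that $G(t)=1$ for some $t\in I$. Suppose that $n_v+h$ and $n_{v'}+h'$ are proportional forms, where $h,h'\in\cH$. At such a $t$ both values are coprime to $P(z')$, while $c_v,c_{v'}<z'$. Hence $c_v=c_{v'}$ and $n_v-n_{v'}=h'-h$. This difference is divisible by $W$, so $n_v=n_{v'}$.

Thus, when $n_v\neq n_{v'}$, the determinant of $n_v+h$ and $n_{v'}+h'$ is nonzero. It is at most $H^C<z'$ in absolute value. For $p>z'$, the events $p\mid F(n_v(t))$ belonging to distinct forms are therefore disjoint, each of probability $k/p$. Their joint law is within $O(p^{-2})$ in total variation of the law of independent events. Couple the two laws for all $p\in(z',z_\ell]$. By Cauchy's inequality and \eqref{psi}, treating the values of $\Psi$ at distinct forms as independent changes $\E\prod_v\Psi(n_v(t))$ by $O(L^Cz'^{-1/2})$.

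If some form occurs only once, the expectation under independence is $0$. All the error terms, summed over the $H^C$ pairs of shapes, give $O(X_i)$.

Otherwise each form occurs once in each tree, so the second tree is a rearrangement of the first. These terms contribute at most $(2^i)!\sum_{T\in\cT}\Psi(T)^2$ in total. Apply the computation above with $\mathfrak s'=\mathfrak s$. By \eqref{psi}, the trees of shape $\mathfrak s$ contribute $O(L^{3k2^i}X_i/(AB))$ to the last sum, apart from the same errors. Summing over $\mathfrak s$ proves the lemma.
\end{proof}

\begin{lemma}\label{step}
Let $i<j$, and let $\cT$ be a regular family of level $i$ with $S(\cT)\geq L^{-e_i}X_iM(\cT)$. Then there is a regular family $\cT_*$ of level $i+1$ with
$$
S(\cT_*)\geq L^{-e_{i+1}}X_{i+1}M(\cT_*).
$$
\end{lemma}

\begin{proof}
Write $X=X_i$, $U=U_i$ and $M=M(\cT)$. The \emph{class} of an extended shape is the pair $\mathfrak c=(a,\,-ub^{-1}\bmod a)$. For the classes occurring in $\cT$ put
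$$
v(\mathfrak c)=\frac1{a^2U},\qquad \mathfrak m(\mathfrak c)=\sum\frac1{AB\alpha\beta}=\sum\frac{\gamma}{Aab},
$$
the sums being over the extended shapes of class $\mathfrak c$ that occur in $\cT$. A shape allows at most $L$ values of $\gamma$. Indeed $\gamma=1$ if $i=0$, and otherwise $\gamma$ divides $\beta_0(n')$, which is recorded in the shape. Also $\alpha,\beta\leq H$ and $a\leq H^2$. Hence
\begin{equation}\label{masses}
\sum_{\mathfrak c}\mathfrak m(\mathfrak c)\leq L^2M,\qquad\sum_{\mathfrak c}v(\mathfrak c)\leq\frac LU.
\end{equation}

The ratios $\mathfrak m(\mathfrak c)/v(\mathfrak c)$ lie in $[H^{-C},H^C]$, so they occupy at most $L$ dyadic intervals. Split $\cT$ according to this interval and, if $i+1<j$, according to $\lfloor\log\alpha_{i+1}(n)\rfloor$. One part $\cT'$ has $S(\cT')\geq L^{-2}S(\cT)$, and it is again regular. Let $\mathcal C$ be the set of its classes, and put
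$$
V=\sum_{\mathfrak c\in\mathcal C}v(\mathfrak c),\qquad \Theta=\frac{M^2}{UV}.
$$
By \eqref{masses} we have $\Theta\geq M^2/L$.

For a tree of class $\mathfrak c$, the integer $Z=w'/b$ satisfies $Z\equiv-ub^{-1}\pmod a$ and $Z\asymp X/(aU)$. So only $O(XV)$ pairs $(a,Z)$ occur in $\cT'$. By \eqref{stable},
$$
f(w)f(w')=\xi(a)f(Z)\cdot\xi(b)f(w/a),
$$
and for compatible trees
$$
\xi(b)f(w/a)\cdot\xi(\tilde b)f(\tilde w/a)=f(w_*)f(w_*').
$$
Cauchy's inequality in $(a,Z)$ now gives
\begin{equation}\label{cauchy}
\sum_{\substack{T,\tilde T\in\cT'\\ \text{compatible}}}\Psi(T_*)f(w_*)f(w_*')\gg\frac{S(\cT')^2}{XV}\geq L^{-2e_i-4}X_{i+1}\Theta.
\end{equation}

We first remove the terms with $u_*=0$. For these $u\tilde b=\tilde ub$ by \eqref{ustar}. Since $0<|u|,|\tilde u|<y$, this forces $b=\tilde b$ and $u=\tilde u$. So they are exactly the pairs with the same $w,w',a,b$. By Lemma \ref{orth} with $\chi=(a,b)$, their contribution is
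$$
\ll L^{3k2^i}XM\leq L^{3k2^i+1}U^{-1}X_{i+1}\Theta=L^{-2e_i-17}X_{i+1}\Theta,
$$
which is negligible in \eqref{cauchy}.

Let $\cT''$ be the family of the remaining trees $T_*$. It satisfies (R1). The first two bounds in (R2) follow from \eqref{merge} and \eqref{ustar}. If $i+1<j$, then \eqref{ww} gives
$$
B_*\asymp r(\tilde n)\prod_{i'\leq i}U_{i'}\alpha_{i'}(\tilde n).
$$
So (G3) for $\tilde n$, together with the choice of $\cT'$, gives
$$
\frac{b_*}{a_*}\asymp U_{i+1}\frac{\alpha_{i+1}(\tilde n)}{\alpha_{i+1}(n)}\asymp U_{i+1}.
$$
This proves (R2).

For (R4), let $\tau_H(w)$ count the divisors of $w$ with no prime factor above $H$. For a pair $\mathbf w=(w,w')$ put $\Delta(\mathbf w)=L^C\tau_H(w)\tau_H(w')$, with $C$ large. A pair $\mathbf w_*$ arises from at most $\Delta(\mathbf w_*)$ choices of $(\mathbf w,\tilde{\mathbf w})$. Indeed, once $\tilde b\mid w_*$, $b\mid w'_*$, $u$ and $\tilde u$ are chosen, \eqref{ustar} determines $a$. Likewise a pair $\mathbf w$ takes part in at most $\Delta(\mathbf w)$ pairs $\mathbf w_*$. For once $a\mid w$, $b\mid w'$, $\tilde u$ and $u_*$ are chosen, \eqref{ustar} determines $\tilde b$, and the same holds with the two trees interchanged.

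Let $N_*$ be the function in (R4) for $\cT''$. Then $N_*(\mathbf w_*)\leq\Delta(\mathbf w_*)\max N(\mathbf w)^2$, the maximum being over the pairs that take part in $\mathbf w_*$. Hence
$$
\sum_{\mathbf w_*}N_*(\mathbf w_*)^s\leq\sum_{\mathbf w_*}\Delta(\mathbf w_*)^{2s}+\sum_{\mathbf w}\Delta(\mathbf w)^2+\sum_{\mathbf w}N(\mathbf w)^{8s}\ll_sxL^{C_s}.
$$
Here the sums are over pairs obeying (R2), and we used the bound $\sum_{w\leq Y}\tau_H(w)^s\ll_sY(\log H)^{C_s}$. This proves (R4).

Let $\cT_*$ consist of the members of $\cT''$ with $A_*B_*$ squarefree. It is regular. A discarded tree has $p^2\mid w_*$ or $p^2\mid w_*'$ for some $p>y$, and there are $O(xL^C/y)$ such pairs. By (R4) and Cauchy's inequality, the discarded trees contribute $O(xL^Cy^{-1/2})$ to \eqref{cauchy}. Therefore
\begin{equation}\label{newS}
S(\cT_*)\gg L^{-2e_i-4}X_{i+1}\Theta.
\end{equation}

Finally, each shape in $\cT_*$ is a pair of extended shapes in one class of $\mathcal C$, and
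$$
\frac1{A_*B_*}=a^2\cdot\frac{\gamma}{Aab}\cdot\frac{\tilde\gamma}{\tilde Aa\tilde b}.
$$
On $\mathcal C$ the ratio $\mathfrak m/v$ varies by a factor of at most $2$. So \eqref{masses} gives
$$
\sum_{\mathfrak s}\frac1{A_*B_*}\leq\frac1U\sum_{\mathfrak c\in\mathcal C}\frac{\mathfrak m(\mathfrak c)^2}{v(\mathfrak c)}\leq\frac2{UV}\bigg(\sum_{\mathfrak c\in\mathcal C}\mathfrak m(\mathfrak c)\bigg)^2\leq2L^4\Theta.
$$
As $\Theta\geq1/L$, we get $M(\cT_*)\leq2L^4\Theta$. Since $e_{i+1}=2e_i+9$, the lemma follows from \eqref{newS}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{corr}]
Suppose that \eqref{goal} fails. The family of all leaves is regular, by (G3) and \eqref{psi}, and it has $M\leq L$. Since $e_0=k+2$, we may apply Lemma \ref{step} $j$ times. This gives a regular family $\cT$ of level $j$ with
$$
S(\cT)\geq L^{-e_j}X_jM(\cT).
$$
By (G2), (R3) and \eqref{reserve}, for each member of $\cT$ one of $w,w'$ has at least $t=\lceil K\log L\rceil$ distinct prime factors $p\leq H$. The number of integers of size $O(X_j)$ with this property is
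$$
\ll\frac{X_j}{t!}\bigg(\sum_{p\leq H}\frac1p\bigg)^t\leq X_j\Big(\frac{e\log L}{t}\Big)^t\leq X_jL^{-K\log(K/e)}.
$$
Moreover $|u|\ll L^{(5k+22)2^j}$. Cauchy's inequality in $(w,w')$ and Lemma \ref{orth} give
$$
S(\cT)^2\ll X_j^2M(\cT)L^{(8k+22)2^j-K\log(K/e)}.
$$
Since $2e_j\leq(2k+22)2^j$ and $M(\cT)\geq1$, the two bounds for $S(\cT)$ contradict \eqref{jchoice} when $L$ is large. This proves \eqref{goal}, and with it \eqref{onestep} and the theorem.
\end{proof}

\section{Proof of Theorem \ref{main}}

We quote two results. The first is Pintz's form of the Maynard--Tao theorem \cite[Section 2]{P}.

\begin{lemma}\label{pintz}
Let $M\geq1$ be an integer and $k=\lceil C_1M^2e^{4M}\rceil$, where $C_1$ is a large absolute constant. For each admissible set $\cH$ of $k$ nonnegative integers there is $c_1>0$ with the following property. For all large $x$, the set $\cN$ of those $n\in(x,2x]$ for which $n+\cH$ contains at least $M$ primes and $P^-(F(n))>x^{c_1}$ satisfies
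$$
|\cN|\geq\frac{c_1x}{(\log x)^k}.
$$
\end{lemma}

The second is a special case of a theorem of Tao and Ter\"av\"ainen \cite[Theorem 3.1]{TT}, which refines \cite{T,Te}. Given $X$, let $g_\sigma$ be the indicator function of $P^+(n)\leq X^\sigma$.

\begin{lemma}\label{twopoint}
Fix $0<\sigma<1$, a class $b\bmod q$ and integers $h_1\neq h_2$, and let $X\to\infty$. For all $x\in[\sqrt X,X]$ outside a set of logarithmic measure $o(\log X)$, we have
$$
\sum_{\substack{x<n\leq2x\\ n\equiv b\ (q)}}f(n+h_1)f(n+h_2)=o(x)
$$
both for $f=\lambda g_\sigma$ and for $f=g_\sigma-\rho\big(\log x/(\sigma\log X)\big)$.
\end{lemma}

For the first function this is the non-pretentious case of that theorem, because $\lambda g_\sigma$ agrees with $\lambda$ at all primes up to $X^\sigma$. For the second it is the equidistributed case, applied to the pairs $(g_\sigma,g_\sigma)$ and $(g_\sigma,1)$, because smooth numbers are equidistributed among the classes to any fixed modulus.

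Now let $M=\lceil2(m+1)/\varrho\rceil$, and take $k$ as in Lemma \ref{pintz}. Let $\cH$ consist of the first $k$ primes exceeding $k$. This set is admissible, and its diameter is
$$
O(k\log k)=O(e^{5M})=O(e^{20m/\varrho}).
$$
Fix $\theta\leq\theta_0$ with $\theta^2\leq c_1$. By \eqref{major} and Lemma \ref{pintz}, there is $c_2>0$, depending only on $\cH$ and $\theta$, such that for all large $x$
\begin{equation}\label{mass}
\sum_{n\in\cN}\nu_0(n)\geq c_2x.
\end{equation}
Fix an integer $D>192k/(c_2\varrho^2)$. Let $\cD$ be any set of $D$ integers, each larger in absolute value than the diameter of $\cH$. We shall show that the conclusion of Theorem \ref{main} holds for some $d\in\cD$. This suffices, since it leaves fewer than $D$ exceptional shifts beyond the diameter of $\cH$.

Choose $\sigma_1<\sigma<\sigma'<\sigma_2$ with $\frac12\big(\rho(1/\sigma')-\rho(1/\sigma)\big)>\frac34\varrho$. Let $X$ be large, and let $x=X^{1-o(1)}$ be chosen below. Put
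$$
\mathcal S=\{n:\ X^\sigma<P^+(n)\leq X^{\sigma'},\ \lambda(n)=\varsigma\}.
$$
Then
\begin{equation}\label{decomp}
\1_{\mathcal S}=\tfrac12(1+\varsigma\lambda)(g_{\sigma'}-g_\sigma)=\varrho'+\tfrac12(f_1-f_2+\varsigma f_3-\varsigma f_4),
\end{equation}
where $\varrho'\geq\frac34\varrho$ is independent of $n$, and $f_1,\ldots,f_4$ are the functions of Lemma \ref{twopoint} for $\sigma'$ and $\sigma$. Since $z_1<X^\sigma$, each of them satisfies \eqref{stable}, with $\xi=1$ or $\xi=\lambda$.

Let $f$ be one of these four functions, let $h\in\cH$, and let $d\neq d'$ lie in $\cD$. The shifts $h+d$ and $h+d'$ are outside $\cH$, so Theorem \ref{corr} applies to them. Choose a constant $K_1$ so large that, in all these cases, the sum in Theorem \ref{corr} is at most $x/D$ in absolute value whenever $z_\ell\geq K_1$. Let $\ell$ be the last index with $z_\ell\geq K_1$. Then $z_\ell<\exp((\log K_1)^2)$, so $\nu_\ell$ is one of finitely many periodic functions. By Lemma \ref{twopoint} we may choose $x=X^{1-o(1)}$ such that, in all these cases,
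$$
\sum_{x<n\leq2x}\nu_\ell(n)f(n+h+d)f(n+h+d')=o(x).
$$
Also $\sum_{x<n\leq2x}\nu_0(n)\sim x$ by Lemma \ref{model}. Expanding the square, we get
$$
\sum_{x<n\leq2x}\nu_0(n)\bigg(\frac1D\sum_{d\in\cD}f(n+h+d)\bigg)^2\leq\frac{3x}D.
$$
In view of \eqref{decomp}, it follows that
$$
\sum_{x<n\leq2x}\nu_0(n)\sum_{h\in\cH}\bigg(\frac1D\sum_{d\in\cD}\1_{\mathcal S}(n+h+d)-\varrho'\bigg)^2\leq\frac{12kx}D<\frac{\varrho^2}{16}c_2x.
$$
Comparing this with \eqref{mass}, we find $n\in\cN$ such that
\begin{equation}\label{many}
|\{d\in\cD:\ n+h+d\in\mathcal S\}|\geq\frac{\varrho D}2\qquad\text{for every }h\in\cH.
\end{equation}

Sum \eqref{many} over $M$ values of $h$ for which $n+h$ is prime. We see that some $d\in\cD$ has $p+d\in\mathcal S$ for at least $\varrho M/2\geq m+1$ primes $p\in n+\cH$. These primes are of size $X^{1+o(1)}$, so they satisfy \eqref{special}. This holds for every large $X$, and $\cD$ is finite. Hence one $d\in\cD$ serves for arbitrarily large $X$, and Theorem \ref{main} is proved. \qed

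\begin{remark}
Several shifts can be treated at once. Take $M=\lceil4(m+1)/\varrho\rceil$ instead. Then \eqref{many} gives at least $\varrho D/4$ shifts, each of which serves for $m+1$ primes of $n+\cH$. If $D\geq2^{k+2}s/\varrho$, then $s$ of these shifts serve for the same primes. So every infinite set of integers contains distinct $d_1,\ldots,d_s$ for which there are infinitely many bounded clusters of $m+1$ primes satisfying \eqref{special} for all of $d=d_1,\ldots,d_s$.
\end{remark}

\begin{thebibliography}{MT}
\bibitem[C]{C} B. Chen, \emph{Small gaps between almost-twin primes}, preprint, 2024.
\bibitem[HR]{HR} H. A. Helfgott and M. Radziwi\l\l, \emph{Expansion, divisibility and parity}, arXiv:2103.06853.
\bibitem[H]{H} S. D. Hughes, \emph{Two-point Chowla and multiplicative functions at shifted primes}, arXiv:2612.15815.
\bibitem[IK]{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.
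\bibitem[LP]{LP} H. Li and H. Pan, \emph{Bounded gaps between primes of a special form}, Int. Math. Res. Not. (2015).
\bibitem[L]{L} J. D. Lichtman, \emph{Primes in arithmetic progressions to large moduli, and shifted primes without large prime factors}, arXiv:2211.09641.
\bibitem[LT]{LT} J. D. Lichtman and J. Ter\"av\"ainen, \emph{On the Hardy--Littlewood--Chowla conjecture on average}, Forum Math. Sigma \textbf{10} (2022).
\bibitem[MT]{MT} H. Maier and G. Tenenbaum, \emph{On the set of divisors of an integer}, Invent. Math. \textbf{76} (1984), 121--128.
\bibitem[M]{M} J. Maynard, \emph{Small gaps between primes}, Ann. of Math. \textbf{181} (2015), 383--413.
\bibitem[O1]{O1} OpenAI, \emph{The Poisson--Dirichlet law for prime predecessors}, preprint, 2026.
\bibitem[O2]{O2} OpenAI, \emph{Prime predecessors with an even number of prime factors}, preprint, 2026.
\bibitem[P]{P} J. Pintz, \emph{Patterns of primes in arithmetic progressions}, arXiv:1509.01564.
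\bibitem[T]{T} T. Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi \textbf{4} (2016).
\bibitem[TT]{TT} T. Tao and J. Ter\"av\"ainen, \emph{Quantitative correlations and some problems on prime factors of consecutive integers}, arXiv:2512.01739.
\bibitem[Te]{Te} J. Ter\"av\"ainen, \emph{On binary correlations of multiplicative functions}, Forum Math. Sigma \textbf{6} (2018).
\bibitem[Z]{Z} Y. Zhang, \emph{Bounded gaps between primes}, Ann. of Math. \textbf{179} (2014), 1121--1174.
\end{thebibliography}

\end{document}
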